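# Largest acylindrical actions beyond hierarchically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abbott, Behrstock and Durham proved that every hierarchically hyperbolic group (HHG) has a largest acylindrical action. We extend this to all groups built from HHGs by iterated amalgams and HNN extensions over virtually polycyclic subgroups, with no condition on the embeddings. The extension fails for edge group $F_2$: we give a compact nonpositively curved square complex whose fundamental group has no universal acylindrical action. In particular, a cocompactly cubulated group need not be an HHG. Finally, we answer a question of the same authors by proving that undistorted purely loxodromic subgroups of HHGs are stable.

## 1. Introduction

An isometric action is *acylindrical* if for every $\varepsilon$ there are $R,N$ such that, whenever $d(x,y)\ge R$, at most $N$ elements move both $x$ and $y$ by at most $\varepsilon$. In this paper, **acylindrical actions are always on geodesic hyperbolic spaces**.

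An action $G\curvearrowright Y$ *dominates* $G\curvearrowright Z$ if $d(z,gz)\le K\,d(y,gy)+K$ for some $y,z,K$ and all $g\in G$. A cobounded acylindrical action is *largest* if it dominates all cobounded acylindrical actions. If it dominates all acylindrical actions, cobounded or not, then $G$ is *strongly $\mathcal{AH}$-accessible* [ABO].

An element is a *generalized loxodromic* if it is loxodromic in some acylindrical action. An acylindrical action is *universal* if all generalized loxodromics are loxodromic in it. Largest actions are universal.

### Previous results

Abbott, Balasubramanya and Osin [ABO] constructed largest actions for mapping class groups, right-angled Artin groups, and many 3-manifold groups and relatively hyperbolic groups. They also found a finitely presented group without one. Abbott, Behrstock and Durham [ABD, Theorem A] proved that every HHG has a largest action. This covers cocompactly cubulated groups with a factor system.

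Later work treated many graph products (Valiunas [Val]), free-by-cyclic groups (Kudlinska–Petyt [KP]) and Coxeter groups (Cashen–Chu–Tao [CCT]). There are also results for special graphs of groups whose largest action is on a tree; see [Bal, Theorem 3.6], [SW] and [She].

Behrstock, Hagen and Sisto asked whether every cocompactly cubulated group is an HHG [BHS2, Question A]. Shepherd [She] found cubulations with no factor system. He proposed answering the question by finding a cubulated group with no largest action, but showed that his own candidate has one.

The second main theorem of [ABD], Theorem B, gives every HHG a structure in which a finitely generated subgroup is stable exactly when it quasi-isometrically embeds in the top-level hyperbolic space $\mathcal CS$. The first part of their Question C asks whether, when the action on $\mathcal CS$ is universal, stability is equivalent to being undistorted and purely loxodromic. Such a characterization was known for mapping class groups [BBKL], right-angled Artin groups [KMT] and Coxeter groups [CCT].

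### New results

**Theorem 1.** *Let $\mathscr C$ be the smallest class of groups that*

- *contains all HHGs, all finitely generated Coxeter groups, and all groups that are not acylindrically hyperbolic, and*
- *contains the fundamental group of every finite graph of groups with vertex groups in $\mathscr C$ and virtually polycyclic edge groups.*

*Every group in $\mathscr C$ is strongly $\mathcal{AH}$-accessible. In particular, it has a largest acylindrical action.*

The splittings need not be acylindrical, and the edge groups may be distorted. The class includes all tubular groups, all finite graphs of virtually polycyclic groups, and all amalgams of mapping class groups over abelian subgroups.

For example, it contains
$$\langle x,y,s,t\mid [x,y]=1,\ s^{-1}xs=x^2y,\ t^{-1}xt=x^2y^{-1}\rangle .$$
This group is acylindrically hyperbolic (apply (F3) below to $s$) and has superquadratic Dehn function [BB]. It is therefore not even quasi-isometric to an HHG, a Coxeter group or a free-by-cyclic group.

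The theorems of [ABD] and [CCT] are the base cases of Theorem 1. The new ingredient is a general combination theorem.

A *path* in a tree will mean a finite geodesic with at least one edge. We write $G_I$ for the pointwise stabilizer of a path $I$. An action on a tree has *finite depth* if there is an integer $D\ge2$ such that:

- **(D1)** every finite path stabilizer has order at most $D$;
- **(D2)** if $I_1\subset\dots\subset I_k$ are paths and each $G_{I_{j+1}}$ has infinite index in $G_{I_j}$, then $k\le D$.

A subset $B\subset G$ is *universally bounded in $G$* if $Bz$ is bounded for every acylindrical action $G\curvearrowright Z$ and every $z\in Z$.

**Theorem 2.** *Let $G$ be the fundamental group of a finite graph of groups. Suppose that:*

*(a) every vertex group is strongly $\mathcal{AH}$-accessible;*

*(b) every edge group is virtually cyclic, or is universally bounded in the vertex groups at both of its ends;*

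*(c) the action on the Bass–Serre tree has finite depth.*

*Then $G$ is strongly $\mathcal{AH}$-accessible.*

The next theorem shows that (c) cannot be dropped, and that the factor system cannot be dropped from [ABD, Theorem A].

**Theorem 3.** *Let $G$ have generators $a_0,a_1,a_2,b,h_0,h_1,h_2,t$ and relations*
$$h_ia_j=a_{j+i}h_{i-j},\qquad [h_i,b]=1\quad(i,j\in\mathbb Z/3),\qquad [t,a_0]=[t,b]=1 .$$
*Then $G$ acts freely and cocompactly on a CAT(0) square complex, and it is an HNN extension of an HHG over $F_2$. No finite-index subgroup of $G$ has a universal acylindrical action. In particular, $G$ has no largest acylindrical action and is not virtually an HHG.*

This answers [BHS2, Question A] negatively. It also shows that the restriction on edge groups in Theorem 1 is sharp in the following sense. A finitely generated subgroup of an HHG is virtually abelian or contains $F_2$ [DHS]. So a finite graph of HHGs with finitely generated edge groups has a largest action whenever no edge group contains $F_2$, and the conclusion can fail for $F_2$ itself.

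Our last result strengthens [ABD, Theorem B].

**Theorem 4.** *Let $(G,\mathfrak S)$ be any HHG, with maximal domain $S$, and let $H\le G$ be finitely generated. An orbit map $H\to\mathcal CS$ is a quasi-isometric embedding if and only if $H$ is undistorted and every infinite-order element of $H$ is loxodromic on $\mathcal CS$.*

*Consequently, $H$ is stable if and only if it is undistorted and all its infinite-order elements are Morse in $G$. The first part of [ABD, Question C] has a positive answer.*

## 2. Preliminaries

Call a generating set $X$ of $G$ *acylindrical* if $\operatorname{Cay}(G,X)$ is hyperbolic and the action on it is acylindrical. Two generating sets are *equivalent* if each is bounded in the word metric of the other. Equivalence preserves acylindricity.

By the Švarc–Milnor lemma, **$G$ is strongly $\mathcal{AH}$-accessible if and only if it has a universally bounded acylindrical generating set.**

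Finite sets are universally bounded. So are inverses, finite unions and finite products of universally bounded sets. A set that is universally bounded in a subgroup of $G$ is universally bounded in $G$, since acylindricity passes to subgroups.

We use the following known results.

**(F1)** A group with an unbounded orbit in an acylindrical action is virtually cyclic or acylindrically hyperbolic [Osi, Theorem 1.1]. In the latter case it contains $F_2$. Hence a virtually polycyclic subgroup is virtually cyclic or universally bounded.

**(F2)** In an acylindrical action, every element is elliptic or loxodromic, and the stable translation lengths of loxodromics have a positive lower bound [Bow, Lemma 2.2].

**(F3)** Every generalized loxodromic is loxodromic on $\operatorname{Cay}(G,X)$ for some acylindrical $X$ [Osi, Theorem 1.4]. If $G$ acts on a tree and $g$ has an axis containing a path with finite stabilizer, then $g$ is a generalized loxodromic ([MO, Corollary 4.3] together with [Osi, Theorem 1.4]).

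**(F4)** If $c$ is a generalized loxodromic, then
$$E(c)=\{g\in G: \langle c\rangle\cap g\langle c\rangle g^{-1}\ne1\}$$
is a virtually cyclic subgroup [DGO, Lemma 6.5 and Corollary 6.6].

**(F5)** Let $Y$ be obtained from a connected hyperbolic graph $Y_0$ by adding edges. Suppose that $Y_0$-geodesics between $Y$-adjacent vertices have uniformly bounded $Y$-diameter. Then $Y$ is hyperbolic [KR, Proposition 2.5].

Recall the meaning of $H\hookrightarrow_h(G,X)$ [DGO]. The set $X\cup H$ generates $G$, and $\operatorname{Cay}(G,X\sqcup H)$ is hyperbolic. Moreover, for each $n$, only finitely many elements of $H$ can be reached from $1$ by an edge-path of length at most $n$ that uses no $H$-labelled edge between points of $H$.

**(F6)** If $X$ is acylindrical and $c$ is loxodromic on $\operatorname{Cay}(G,X)$, then $E(c)\hookrightarrow_h(G,X)$ [Hul, §3], and $X\cup E(c)$ is acylindrical [ABO, §5].

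**(F7)** If $H\hookrightarrow_h(G,X)$, the set $X\cup H$ is acylindrical, and $F$ is an acylindrical generating set of $H$, then $X\cup F$ is acylindrical. This is the theorem on structures induced from strongly hyperbolically embedded subgroups in [ABO, §5].

**Lemma 2.1.**

1. *If $X$ is acylindrical and $C\le G$ is virtually cyclic or universally bounded, then $X\cup C$ is acylindrical.*
2. *Let $B$ be a universally bounded generating set and $c$ a generalized loxodromic. If $B\cup E(c)$ is acylindrical, then so is $B$.*

*Proof.* (1) If $C$ is bounded in the $X$-metric, then $X\cup C$ is equivalent to $X$. Otherwise $C$ is virtually cyclic and contains a loxodromic $c$. Then $C$ has finite index in $E(c)$, so $X\cup C$ is equivalent to $X\cup E(c)$. Apply (F6).

(2) Choose an acylindrical $X$ for which $c$ is loxodromic. Since $B$ is bounded in the $X$-metric, we may assume $B\subset X$. By (F6), $E(c)\hookrightarrow_h(G,X)$. The finiteness condition passes from $X$ to its subset $B$, and $\operatorname{Cay}(G,B\sqcup E(c))$ is hyperbolic by hypothesis. Thus $E(c)\hookrightarrow_h(G,B)$. Apply (F7) with a finite generating set $F$ of $E(c)$, and note that $B\cup F$ is equivalent to $B$. ∎

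## 3. An acylindrical action built from a tree

In this section $G$ acts on a tree $T$ without inversions, transitively on edges, and with finite depth, with constant $D$.

Let $\mathcal E$ be the set of unoriented edges of $T$, and let $\mathcal E_v$ be the set of edges at a vertex $v$. For $e,f\in\mathcal E$, let $[e,f]$ be the path with first edge $e$ and last edge $f$. Its stabilizer is $G_e\cap G_f$. Call $e$ and $f$ *linked* if this group is infinite. In that case any two edges of $[e,f]$ are linked.

Suppose we are given a $G$-invariant family of connected hyperbolic graphs $Y_v$, with vertex sets $\mathcal E_v$, such that:

- $G_v$ acts acylindrically on $Y_v$;
- distinct linked elements of $\mathcal E_v$ are adjacent in $Y_v$.

There are at most two orbits of vertices in $T$, so all constants are uniform in $v$. Let $Y_0=\bigcup_vY_v$, a connected graph with vertex set $\mathcal E$. Form $Y$ from $Y_0$ by joining every pair of distinct linked elements of $\mathcal E$. Write $d$ for the metric of $Y$.

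**Proposition 3.1.** *The graph $Y$ is hyperbolic, and $G$ acts acylindrically on it.*

The proof occupies the rest of this section.

### Hyperbolicity

Each $e\in\mathcal E$ separates, in $Y_0$, the edges of $T$ on one side of $e$ from those on the other. Thus $Y_0$ consists of uniformly hyperbolic graphs glued at points in a tree pattern, and is hyperbolic.

If $e,f$ are linked, consecutive edges of $[e,f]$ are adjacent in $Y_0$. So the vertices of a $Y_0$-geodesic from $e$ to $f$ are exactly the edges of $[e,f]$. They have $Y$-diameter at most $1$. By (F5), $Y$ is hyperbolic.

### Projections

For a vertex $v$ of $T$, let $p_v(e)\in\mathcal E_v$ be the edge at $v$ pointing towards $e$, with $p_v(e)=e$ if $e\in\mathcal E_v$. Put
$$d_v(e,f)=d_{Y_v}(p_v(e),p_v(f)).$$
This is nonzero exactly when $v$ is an interior vertex of $[e,f]$. In that case $p_v(e),p_v(f)$ are the two edges of $[e,f]$ at $v$.

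If $e,f$ are linked, or are adjacent in some $Y_w$, it follows that $d_v(e,f)\le1$. Hence
$$d_v(e,f)\le d(e,f)\qquad\text{for all }e,f,v.\tag{3.1}$$

### Gaps

A *gap* is a path that is minimal, under inclusion, among paths with at least two edges and finite stabilizer. The set of gaps is $G$-invariant.

No gap contains another. So the gaps in $[e,f]$ are linearly ordered by their first edges, or equivalently by their last edges. Let $n(e,f)$ be the number of gaps in $[e,f]$. A gap of $[e,f]$ with last edge $x$ has position $n(e,x)$ in this order.

**Lemma 3.2.** *Each edge of a path lies in at most $D$ of the gaps contained in that path.*

*Proof.* If edge stabilizers are finite, the gaps are the two-edge paths, and the claim is clear. Otherwise every proper subpath of a gap has infinite stabilizer.

Number the edges of the path consecutively. Let $[\alpha_j,\beta_j]$, for $1\le j\le k$, be the gaps containing edge $i$, ordered so that
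$$\alpha_1<\dots<\alpha_k\le i\le\beta_1<\dots<\beta_k .$$
Put $I_j=[i,\beta_j]$. For $j<k$, the group $G_{[\alpha_{j+1},\beta_j]}$ is an infinite subgroup of $G_{I_j}$. Its intersection with $G_{I_{j+1}}$ is the finite group $G_{[\alpha_{j+1},\beta_{j+1}]}$. So $G_{I_{j+1}}$ has infinite index in $G_{I_j}$, and (D2) gives $k\le D$. ∎

**Lemma 3.3.** *With $\Lambda=D+1$, we have*
$$|n(e,f)-n(e',f')|\le\Lambda\,\big(d(e,e')+d(f,f')\big).$$

*Proof.* By symmetry and induction, it suffices to show that $n(e,f)\le n(e,f')+\Lambda$ when $f,f'$ are adjacent in $Y$. In that case $n(f',f)\le1$, since $[f',f]$ has infinite stabilizer or has two edges.

The intersection $J=[e,f]\cap[e,f']$ is an initial subpath of $[e,f]$, and the remaining edges of $[e,f]$ lie in $[f',f]$. So each gap of $[e,f]$ lies in $[e,f']$, lies in $[f',f]$, or contains the last edge of $J$. Apply Lemma 3.2. ∎

### Acylindricity

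The division into two cases below is modelled on [BHS1, Theorem 14.3].

Fix an integer $\varepsilon\ge1$. Let $R_0,N_0$ be acylindricity constants for the actions $G_v\curvearrowright Y_v$ with parameter $2\varepsilon$. Set
$$M=\max\{R_0,2\varepsilon+2\},\qquad K=\Lambda\varepsilon+D .$$
Suppose $d(e,f)\ge(M+1)(2K+1)+1$. We bound the size of
$$Q=\{g\in G: d(e,ge)\le\varepsilon,\ d(f,gf)\le\varepsilon\}.$$

**Case 1: $d_v(e,f)\ge M$ for some $v$.** Let $g\in Q$. By (3.1),
$$d_{gv}(e,f)\ge d_{gv}(ge,gf)-2\varepsilon\ge2 .$$
So $gv$ is an interior vertex of $[e,f]$, and the two edges of $[e,f]$ at $gv$ are not linked. They form a gap, in position $n(e,p_{gv}(f))$.

By (3.1) again, $d(p_{gv}(f),p_{gv}(gf))\le\varepsilon$. Lemma 3.3 shows that this position differs by at most $2\Lambda\varepsilon$ from
$$n(ge,p_{gv}(gf))=n(e,p_v(f)).$$
Thus there are at most $4\Lambda\varepsilon+1$ possibilities for $gv$.

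If $g,g'\in Q$ and $gv=g'v$, then $g^{-1}g'\in G_v$ moves $e$ and $f$ by at most $2\varepsilon$. By (3.1), it moves $p_v(e)$ and $p_v(f)$ by at most $2\varepsilon$ in $Y_v$. There are at most $N_0$ such elements. Hence $|Q|\le(4\Lambda\varepsilon+1)N_0$.

**Case 2: $d_v(e,f)<M$ for all $v$.** We first show that $[e,f]$ contains many gaps.

Start at $x=e$. Let $y$ be the last edge of $[x,f]$ that is equal or linked to $x$. If $y=f$, stop. Otherwise let $x'$ be the next edge. Then $[x,x']$ contains a gap and $d(x,x')\le M+1$. Repeat from $x'$.

The gaps found in this way are distinct, because successive paths $[x,x']$ share only one edge. Therefore $d(e,f)\le(M+1)n(e,f)+1$, and so $n(e,f)\ge2K+1$.

Let $I$ be the gap in position $K+1$ of $[e,f]$, and let $x$ be its last edge. For $g\in Q$, the gap $gI$ has position $K+1$ in $[ge,gf]$.

The gaps of $[ge,gf]$ that share an edge with $[ge,e]$ come first in the order. By Lemmas 3.2 and 3.3, there are at most $n(ge,e)+D\le K$ of them. The same holds at the other end. So $gI$ shares no edge with $[ge,e]$ or $[f,gf]$.

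It follows that $gI\subset[e,f]$, and that $[e,f]$ and $[ge,gf]$ traverse $gI$ in the same direction. Its position in $[e,f]$ is therefore $n(e,gx)$, which is within $\Lambda\varepsilon$ of $n(ge,gx)=K+1$. This leaves at most $2\Lambda\varepsilon+1$ possibilities for the oriented path $gI$. Since $|G_I|\le D$ by (D1), we get $|Q|\le(2\Lambda\varepsilon+1)D$.

This proves Proposition 3.1. ∎

## 4. Proofs of Theorems 1 and 2

### Proof of Theorem 2

**Step 1: reduction to one edge.** We induct on the number of edges, the case of no edges being (a).

Delete one edge. Each remaining component satisfies (a)–(c), since its Bass–Serre tree is a subtree of the original tree with the same path stabilizers. By induction, its fundamental group is strongly $\mathcal{AH}$-accessible.

Collapsing these components gives a one-edge splitting of $G$ satisfying (a) and (b). It also satisfies (c). Indeed, a path in the collapsed tree has the same stabilizer as the path in the original tree with the same first and last edges, and this correspondence preserves inclusion.

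So assume there is one edge, and use the notation of Section 3.

**Step 2: the graphs $Y_v$.** Choose a representative $v$ of each vertex orbit. Choose a symmetric, universally bounded, acylindrical generating set $X_v$ of $G_v$ containing $1$. Let $e_i$ represent the one or two $G_v$-orbits in $\mathcal E_v$. By (b) and Lemma 2.1(1), the set
$$\widehat X_v=X_v\cup\bigcup_iG_{e_i}$$
is an acylindrical generating set of $G_v$.

Form a graph on $\mathcal E_v$ by joining $ge_i$ to $gxe_j$, when they are distinct, for all $g\in G_v$, $x\in X_v$ and $i,j$. Call these graph edges and their $G$-translates *basic*.

The map $g\mapsto ge_1$ is an equivariant quasi-isometry from $\operatorname{Cay}(G_v,\widehat X_v)$ to this graph. It is Lipschitz and coarsely onto. For the reverse inequality, the vertex $ge_i$ corresponds to the coset $gG_{e_i}$, of diameter at most $1$, and adjacent vertices correspond to cosets at distance at most $1$.

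So the graph is hyperbolic and $G_v$ acts acylindrically on it. Linked elements of $\mathcal E_v$ have infinite common stabilizer, and hence lie at uniformly bounded distance. Joining all distinct linked pairs therefore changes the metric only up to bi-Lipschitz equivalence.

Let $Y_v$ be the resulting graph, and define the remaining $Y_v$ by translation. Proposition 3.1 gives an acylindrical action $G\curvearrowright Y$.

**Step 3: the corresponding generating set.** Fix $e_0\in\mathcal E$ and put $C=G_{e_0}$. Since $G$ is transitive on the vertices of $Y$, the set
$$\Sigma=\{g\in G:d(e_0,ge_0)\le1\}$$
is an acylindrical generating set.

For each representative $v$, choose $r_i\in G$ with $r_ie_0=e_i$. Let $B$ be the union of the finitely many sets $r_i^{-1}X_vr_j$. Then $B$ is universally bounded and contains $1$.

The elements $e_0$ and $ge_0$ are equal or joined by a basic edge exactly when $g\in CBC$. Thus
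$$\Sigma=CBC\cup L,\qquad L=\{g\in G: C\cap gCg^{-1}\text{ is infinite}\}.$$

**Step 4: the case where $C$ is universally bounded in $G$.** Take an acylindrical action $G\curvearrowright Z$ and a point $z\in Z$. For $g\in L$, the infinite group $C\cap gCg^{-1}$ moves both $z$ and $gz$ by at most $\operatorname{diam}(Cz)$. Acylindricity bounds $d_Z(z,gz)$ independently of $g$.

So $L$ is universally bounded, and hence so is $\Sigma$. This is the required generating set.

**Step 5: the remaining case.** If $C$ is not universally bounded in $G$, then by (b) it is virtually cyclic, and by (F2) it contains a generalized loxodromic $c$ of $G$. Then $L=E(c)\supset C$.

Let $F$ be a finite generating set of $E(c)$. The set $B\cup F$ is universally bounded and generates $G$. Moreover $B\cup F\cup E(c)$ is equivalent to $\Sigma$, so it is acylindrical. By Lemma 2.1(2), $B\cup F$ is acylindrical. ∎

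### Proof of Theorem 1

We first check the base cases.

- For an HHG, the proof of [ABD, Theorem 5.1] gives an acylindrical generating set consisting of a finite set and finitely many subgroups, each elliptic in every acylindrical action.
- For a Coxeter group, the action of [CCT] is obtained by coning off the cosets of the finitely many wide special subgroups. These are neither virtually cyclic nor acylindrically hyperbolic, so they are universally bounded by (F1).
- For a group that is not acylindrically hyperbolic, take a finite generating set if it is virtually cyclic, and the whole group otherwise.

It remains to check (b) and (c) for virtually polycyclic edge groups. Condition (b) follows from (F1). A virtually polycyclic group is virtually torsion-free, so its finite subgroups have bounded order. This gives (D1). Hirsch length strictly decreases on passing to an infinite-index subgroup, which gives (D2). Theorem 2 completes the proof. ∎

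## 5. Proof of Theorem 3

Shepherd [She] used long finite overlaps between axes in a product of trees to build staircases. We add a generator $b$ that turns such finite overlaps into infinite subgroups, which every acylindrical action detects. The relations $h_ia_j=a_{j+i}h_{i-j}$ form a linear bireversible automaton, of the kind studied in [BDR].

### The square complex

Call $a_0,a_1,a_2,b$ *vertical* and $h_0,h_1,h_2,t$ *horizontal*. Each of the fourteen relations is a square whose sides alternate between these types. So the link of the unique vertex of the presentation complex is bipartite.

The four corners of the square $h_ia_j=a_{j+i}h_{i-j}$ carry the index pairs
$$(i,j),\qquad(i,j+i),\qquad(i-j,j),\qquad(i-j,j+i).$$
Each is a bijective function of $(i,j)\in(\mathbb Z/3)^2$. Taking the commutator squares into account, we see that the link has no multiple edges. So it has girth at least $4$, and the complex is nonpositively curved.

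Let $\Gamma$ be the group obtained by omitting $t$ and its two relations. The link of its complex is complete bipartite, so the universal cover is a product of two locally finite trees [Wis]. This product has an invariant factor system, so $\Gamma$ is an HHG [BHS1].

The subgroups
$$V=\langle a_0,a_1,a_2,b\rangle,\qquad W=\langle h_0,h_1,h_2\rangle$$
act simply transitively on the vertices of the two factor trees through the base vertex. They are free on the displayed generators, and $V\cap W=1$.

Put $a=a_0$ and $C=\langle a,b\rangle\cong F_2$. Then $G$ is the HNN extension of $\Gamma$ in which $t$ centralizes $C$. Write $b_i=a^iba^{-i}$ for $i\in\mathbb Z$. These elements freely generate a subgroup of $C$.

### Intersections of conjugates

**Lemma 5.1.** *For each $n\ge2$ there is $w\in W$ that centralizes $K_n=\langle b_0,\dots,b_{n-1}\rangle$ and satisfies $C\cap w^{-1}Cw=K_n$.*

*Proof.* For $\sigma\in(\mathbb Z/3)^n$, put $w(\sigma)=h_{\sigma_n}\cdots h_{\sigma_1}$. Moving $a$ leftwards through this word gives
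$$w(\sigma)\,a=a_{\lambda(\sigma)}\,w(M\sigma),$$
where
$$\lambda(\sigma)=\sigma_1+\dots+\sigma_n,\qquad M=I-N,\qquad (N\sigma)_j=\sigma_1+\dots+\sigma_{j-1}.$$
The matrix $M$ is unipotent, hence invertible.

By induction on $i<n$, the functional $\lambda N^i$ involves only $\sigma_1,\dots,\sigma_{n-i}$ and has coefficient $1$ on $\sigma_{n-i}$. Thus $\lambda,\lambda N,\dots,\lambda N^{n-1}$ is a basis of the dual space, and so is $\lambda,\lambda M,\dots,\lambda M^{n-1}$. Consequently, for $\sigma\ne0$, the sequence $\lambda_i=\lambda(M^i\sigma)$, $i\in\mathbb Z$, never has $n$ consecutive zeros.

Solving $n-1$ linear equations, choose $\sigma\ne0$ with
$$\lambda_0=\dots=\lambda_{n-2}=0 .$$
Then $\lambda_{-1}\ne0$ and $\lambda_{n-1}\ne0$. Put $\omega_i=w(M^i\sigma)$ and $w=\omega_0$. We have
$$\omega_i\,a=a_{\lambda_i}\,\omega_{i+1},\qquad \omega_{i+1}\,a^{-1}=a_{\lambda_i}^{-1}\,\omega_i,\qquad \omega_i\,b=b\,\omega_i.\tag{5.1}$$

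For $0\le i\le n-1$, it follows that $a^{-i}wa^i=\omega_i$ commutes with $b$. So $w$ centralizes $K_n$, and $K_n\subset C\cap w^{-1}Cw$.

Conversely, let $u$ be a reduced word in $a,b$ with $wuw^{-1}\in C$. Call the $a$-exponent sum of a prefix of $u$ its *height*, and let $m$ be the height of $u$.

By (5.1), $wu=u'\omega_m$. Here $u'$ is obtained from $u$ by replacing each letter $a^{\pm1}$ that passes between heights $i$ and $i+1$ by $a_{\lambda_i}^{\pm1}$. The word $u'$ is reduced, because forgetting its subscripts gives back $u$.

Now $\omega_mw^{-1}=u'^{-1}(wuw^{-1})$ lies in $V\cap W=1$. Hence $u'\in C$ and $M^m\sigma=\sigma$.

Since $u'\in C$ and $\lambda_{-1},\lambda_{n-1}\ne0$, all heights lie in $\{0,\dots,n-1\}$. Since $M^m\sigma=\sigma$, we have $\lambda_{m-1}=\lambda_{-1}\ne0$, which forces $m=0$. Therefore $u\in K_n$. ∎

**Lemma 5.2.** *With $w$ as in Lemma 5.1, put $g_n=a\,t\,w^{-1}t$. Then $g_n$ is a generalized loxodromic of $G$, and $a^{-n}g_n^{\,n}$ commutes with $b$.*

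*Proof.* Write $g=g_n$ and $P=aK_na^{-1}=\langle b_1,\dots,b_n\rangle$. Both $t$ and $w$ centralize $K_n$, so
$$g^{-1}ug=a^{-1}ua\qquad(u\in P).\tag{5.2}$$
Applying this $n$ times gives $g^{-n}b_ng^n=b$. Since $b_n=a^nba^{-n}$, the element $a^{-n}g^n$ commutes with $b$.

In the Bass–Serre tree, let $v$ be the vertex with stabilizer $\Gamma$, and let $e$ be the directed edge from $v$ to $tv$, with stabilizer $C$. The edges $ae$ and $atw^{-1}e$ form a directed path from $v$ to $gv$. Directed paths do not backtrack, so its $\langle g\rangle$-translates form an axis for $g$. The stabilizer of this path is
$$aCa^{-1}\cap atw^{-1}Cwt^{-1}a^{-1}=at\,(C\cap w^{-1}Cw)\,t^{-1}a^{-1}=P .$$

Suppose $u$ fixes the path from $v$ to $g^{n+1}v$. Then $g^{-j}ug^j\in P$ for $0\le j\le n$. By (5.2) and induction, $g^{-j}ug^j=a^{-j}ua^j$ for these $j$. Hence
$$u\in P\cap a^nPa^{-n}=\langle b_1,\dots,b_n\rangle\cap\langle b_{n+1},\dots,b_{2n}\rangle=1 .$$
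By (F3), $g$ is a generalized loxodromic. ∎

### No universal action

Let $G_0\le G$ have finite index, and put $r=[G:G_0]!$, so that $G_0$ contains all $r$-th powers. For $k\ge2$, set $n=rk$ and $y_k=g_n^{\,r}$. Restricting acylindrical actions from $G$ shows that each $y_k$ is a generalized loxodromic of $G_0$. By Lemma 5.2,
$$y_k^{\,k}=a^{rk}x_k,$$
where $x_k\in G_0$ commutes with $b$.

Take any acylindrical action $G_0\curvearrowright Z$ and any $z\in Z$. The element $h_0$ commutes with $a$ and with $b$. So $\langle a^r,h_0^r\rangle$ and $\langle b^r,h_0^r\rangle$ are copies of $\mathbb Z^2$ in $G_0$. By (F1), the orbits $\langle a^r\rangle z$ and $\langle b^r\rangle z$ are bounded.

The infinite group $\langle b^r\rangle$ moves both $z$ and $x_kz$ by at most $\operatorname{diam}(\langle b^r\rangle z)$. By acylindricity, $d(z,x_kz)$ is bounded independently of $k$. Hence $d(z,y_k^{\,k}z)\le A$ for some constant $A$ and all $k$.

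The stable translation length of $y_k$ is therefore at most $A/k$. By (F2), $y_k$ is elliptic for all large $k$, so the action is not universal.

Thus $G_0$ has no largest acylindrical action. By [ABD, Theorem A], it is not an HHG. ∎

The group $\Gamma$ has no Morse elements, so it is universally bounded by (F1) and [Sis]. The splitting of $G$ therefore satisfies (a), (b) and (D1), and only (D2) fails.

## 6. Proof of Theorem 4

The strategy of combining sublinear bounds on projections with the distance formula comes from [BBKL].

Suppose first that $H\to\mathcal CS$ is a quasi-isometric embedding. Then $H$ is undistorted, since $G\to\mathcal CS$ is coarsely Lipschitz. Also $H$ is hyperbolic, so its infinite cyclic subgroups are undistorted and act loxodromically.

For the converse, assume that $H$ is undistorted and that its infinite-order elements are loxodromic on $\mathcal CS$. Let $d_H$ be a word metric on $H$ from a finite generating set.

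For $U\ne S$, the group $\operatorname{Stab}_H(U)$ coarsely fixes $\rho^U_S$, so it is a torsion group. Torsion subgroups of HHGs are finite: finitely generated ones are finite by the Tits alternative [DHS], and finite subgroups have bounded order [HHP]. Thus
$$\operatorname{Stab}_H(U)\text{ is finite for every }U\ne S.\tag{6.1}$$

Choose a point in each bounded set $\pi_U(x)$, and in each $\rho^V_U$ with $U,V$ transverse. Then each $d_U$ satisfies the triangle inequality. The axioms and basic results of [BHS2] (see also [ABD, §2.1]) give constants $\kappa\ge1$, $s\ge8\kappa$, $\chi$ and $A$ with the following properties.

- **(H1)** For $x,y,h\in H$, we have $d_U(x,y)\le\kappa\,d_H(x,y)$ and $|d_{hU}(hx,hy)-d_U(x,y)|\le\kappa$.
- **(H2)** If $U,V$ are transverse, then $\min\{d_U(x,\rho^V_U),d_V(x,\rho^U_V)\}\le\kappa$ for all $x$.
- **(H3)** Given $W,x,y$, there is a set of at most $\kappa\,d_W(x,y)+\kappa$ domains properly nested in $W$ such that every $U\sqsubsetneq W$ with $d_U(x,y)\ge s$ is nested in one of them.
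- **(H4)** A set of pairwise non-transverse domains has at most $\chi$ elements [BHS2, Lemma 2.2].
- **(H5)** Call $U$ *relevant* for $x,y$ if $d_U(x,y)\ge s$. Each pair has finitely many relevant domains, and for $x,y\in H$,
$$d_H(x,y)\le A+A\sum_{U\text{ relevant}}d_U(x,y).$$

Property (H5) combines the distance formula with the undistortion of $H$.

**Step 1.** *For every $\eta>0$ there is $M$ such that, for all $x,y\in H$ and $U\ne S$,*
$$d_U(x,y)\ge M\ \Longrightarrow\ d_U(x,y)\le\eta\,d_H(x,y).$$

Choose an integer $r\ge2(s+\kappa)/\eta$. Let $\mathcal U$ be the finite set of domains $V\ne S$ that are relevant for some pair $1,h$ with $d_H(1,h)\le r$. By (6.1), the number $N=\sum_{V\in\mathcal U}|\operatorname{Stab}_H(V)|$ is finite.

If $d_H(z,z')\le r$ and $d_U(z,z')\ge s+\kappa$, then $z^{-1}U\in\mathcal U$. For fixed $U$, this holds for at most $N$ elements $z\in H$.

Cut an $H$-geodesic from $x$ to $y$ into at most $d_H(x,y)/r+1$ pieces of length at most $r$. All but $N$ of them contribute less than $s+\kappa$ to $d_U$. Therefore
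$$d_U(x,y)\le\tfrac\eta2\,d_H(x,y)+(s+\kappa+N\kappa r).$$
Take $M=2(s+\kappa+N\kappa r)$.

**Step 2.** *For every $\eta>0$ there is $M\ge s$ such that, for all $x,y\in H$,*
$$\sum_{U\ne S,\ d_U(x,y)\ge M}d_U(x,y)\le\eta\,d_H(x,y).$$

Let $x=x_0,\dots,x_n=y$ be an $H$-geodesic. For a relevant $U$, let $\beta_U$ be the first index with $d_U(x_{\beta_U},y)\le2\kappa$. Let $\alpha_U$ be the last earlier index with $d_U(x,x_{\alpha_U})\le2\kappa$. Then
$$d_U(x_{\alpha_U},x_{\beta_U})\ge d_U(x,y)-4\kappa\ge\tfrac12d_U(x,y).\tag{6.2}$$
In particular, $\ell_U=\beta_U-\alpha_U\ge4$. For $\alpha_U<i<\beta_U$, the point $x_i$ has $d_U$-distance greater than $2\kappa$ from both $x$ and $y$.

Suppose $U,V$ are relevant and transverse. One of $x,y$, say $x$, satisfies $d_U(x,\rho^V_U)>\kappa$. By (H2), $d_V(x,\rho^U_V)\le\kappa$. Hence $d_V(y,\rho^U_V)>\kappa$, and so $d_U(y,\rho^V_U)\le\kappa$.

An index $i$ lying in both $(\alpha_U,\beta_U)$ and $(\alpha_V,\beta_V)$ would thus give $d_U(x_i,\rho^V_U)>\kappa$ and $d_V(x_i,\rho^U_V)>\kappa$. This contradicts (H2).

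By (H4), each index lies in at most $\chi$ of these open intervals. Therefore
$$\sum_{U\text{ relevant}}\ell_U\le2\sum_{U\text{ relevant}}(\ell_U-1)\le2\chi n .$$
By (6.2) and Step 1, if $M$ is large enough, every $U\ne S$ with $d_U(x,y)\ge M$ satisfies $d_U(x,y)\le\eta\ell_U/(2\chi)$. Summing proves Step 2.

**Step 3: counting relevant domains.** The *level* of $U$ is the largest number of elements in a nesting chain with top $U$. Let $\xi$ be the level of $S$; all other domains have smaller level. For $1\le k\le\xi$, put
$$\Phi_k(x,y)=1+d_S(x,y)+\sum_{\substack{U\ne S\text{ relevant}\\ \operatorname{level}(U)\ge k}}d_U(x,y).$$
*There is a constant $J$ such that, for $k<\xi$, at most $J\,\Phi_{k+1}(x,y)$ domains of level $k$ are relevant.*

Assign to each such $U$ a domain $W$ that properly contains it, is relevant or equal to $S$, and is minimal with these properties. Then $W$ has level at least $k+1$.

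By (H3), $U$ is nested in one of at most $\kappa\,d_W(x,y)+\kappa$ domains $W'\sqsubsetneq W$. If $W'\ne U$, then $W'$ is not relevant, by minimality of $W$. So (H3), applied to $W'$, gives at most $\kappa s+\kappa$ choices for the next domain. Continuing in this way reaches $U$ within $\xi$ steps.

Thus each $W$ is assigned to at most $J_0(d_W(x,y)+1)$ domains, for a uniform $J_0$. Summing over $W$ proves the claim with $J=2J_0$.

**Step 4: induction on level.** We show that for each $k\le\xi$ there is $A_k$ with $d_H\le A_k\Phi_k$ on $H\times H$. For $k=1$ this is (H5).

Given $A_k$ with $k<\xi$, take $M$ from Step 2 for $\eta=1/(2A_k)$. Split the relevant domains of level $k$ according to whether their projection distance is below $M$. Steps 2 and 3 give
$$d_H\le A_k\Phi_k\le A_k(1+MJ)\,\Phi_{k+1}+\tfrac12d_H .$$
So we may take $A_{k+1}=2A_k(1+MJ)$.

Since $\Phi_\xi=1+d_S$, we obtain $d_H\le A_\xi(1+d_S)$. Together with (H1), this shows that $H\to\mathcal CS$ is a quasi-isometric embedding.

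**The consequences.** Apply this equivalence to the structure given by [ABD, Theorem B]. There, stability is equivalent to quasi-isometric embedding in $\mathcal CS$, and an infinite-order element is Morse exactly when it is loxodromic. Hence $H$ is stable if and only if it is undistorted and its infinite-order elements are Morse.

That action is acylindrical, and generalized loxodromics are always Morse [Sis]. So the Morse elements of an HHG are exactly its generalized loxodromics. These are the loxodromics of any universal acylindrical action, which answers the first part of Question C. ∎
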